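\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Transition times of the stochastic Allen-Cahn equation]{On the transition times of the stochastic Allen-Cahn equation and of its backward Euler approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stochastic Allen-Cahn equation with smooth additive noise of small intensity $\eps$ in dimension $d\le3$, with Neumann or periodic boundary conditions, when the constant state $0$ is the only saddle. The equation is not reversible and its invariant measure is not explicit. We prove an Eyring-Kramers law for the time of transition between the two phases. Its prefactor is an infinite product of Gamma functions. We prove the corresponding law for the backward Euler method with step $\tau=O(\sqrt\eps)$. If $\tau/\sqrt\eps\to\theta$, then the ratio of the mean transition times of the scheme and of the equation tends to $e^{-\theta^2/48}$.
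\end{abstract}
\maketitle

\section{Introduction}

Let $\cD$ be a smooth bounded domain in $\R^d$ or a flat torus, $d\le3$, and let $H=L^2(\cD)$, taken with respect to normalized Lebesgue measure. For small $\eps>0$ we consider
\begin{equation}\label{sac}
\dd u+Au\,\dd t+f(u)\,\dd t=\sqrt{2\eps}\,\dd W,\quad t>0;\qquad u(0)=u_0 .
\end{equation}
Here $Au=-\nabla\cdot(\kappa\nabla u)$ with $\kappa>0$ smooth, under the Neumann condition if $\cD$ has a boundary. The nonlinearity is $f=F'$ with $F(r)=\frac14(1-r^2)^2$, and $W$ is a $Q$-Wiener process. We assume that $A$ and $Q$ have a common orthonormal eigenbasis $e_0=1,e_1,\dots$, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$ and $q_0,q_1,\dots$, and that
\begin{equation}\label{ass}
\lambda_1>1,\quad q_0=1,\quad 0\le q_k<1\ (k\ge1),\quad \|A^{\frac12}Q^{\frac12}\|_{\mathrm{HS}}^2=\sum_k\lambda_kq_k<\infty .
\end{equation}
The first condition makes $0$ the only saddle between the stable states $\pm1$. The others hold for $Q=(I+A)^{-r}$ with $r>1+d/2$. On a torus with constant $\kappa$ they hold for every stationary noise whose covariance function is smooth, nonnegative and of mean one. The noise may be degenerate.

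The backward Euler method with step $\tau$ and grid $t_n=n\tau$ reads
\begin{equation}\label{be}
u^n-u^{n-1}+\tau Au^n+\tau f(u^n)=\sqrt{2\eps}\,\Delta W^n,\quad n\ge1;\qquad u^0=u_0 .
\end{equation}
Kov\'acs, Larsson and Lindgren \cite{KLL} proved that it converges pathwise and strongly on bounded time intervals. One of the main reasons to simulate \eqref{sac}, however, is to observe changes of phase, and these take a time that is exponentially large in $1/\eps$. We ask how long they take, and whether \eqref{be} gives the right answer.

Let $J(u)=\frac12\|A^{\frac12}u\|^2+\langle F(u),1\rangle$ be the energy. We take a deterministic $u_0\in H^1(\cD)$ in the well of $-1$, that is, $J(u_0)<J(0)=\frac14$ and $\langle u_0,1\rangle<0$. For fixed $a\in(0,1)$ the transition times are
$$
T=\inf\{t:\langle u(t),1\rangle\ge a\},\qquad T_\tau=\inf\{t_n:\langle u^n,1\rangle\ge a\}.
$$
With $\beta_k=\sqrt{1+3q_k}$ we put
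\begin{align}
\rho_k&=\frac{\Gamma(\lambda_k)\,\Gamma(\lambda_k+2)}{\Gamma(\lambda_k+1-\beta_k)\,\Gamma(\lambda_k+1+\beta_k)},\label{rho}\\
\cT(\eps,\tau)&=\pi\sqrt2\,\Big(\prod_{k\ge1}\rho_k\Big)^{\frac12}\exp\Big(\frac1\eps\Big(\frac14-\frac{\tau^2}{48}\Big)\Big).\label{cT}
\end{align}
We have two main results. In Theorem~\ref{thm:be} (the scheme) we prove that, for every $M$,
$$
\E T_\tau=(1+o(1))\,\cT(\eps,\tau)\quad\text{as }\eps\to0,\text{ uniformly in }0<\tau\le M\sqrt\eps .
$$
In Theorem~\ref{thm:sac} (the equation) we prove that
$$
\E T=(1+o(1))\,\cT(\eps,0).
$$
Both times are asymptotically exponentially distributed. Consequently,
$$
\E T_\tau/\E T\to e^{-\theta^2/48}\quad\text{if }\tau/\sqrt\eps\to\theta\in[0,\infty).
$$
Thus, in this range, the relative error of the scheme tends to zero exactly when $\tau=o(\sqrt\eps)$. For a first order method one might expect an error of order $\tau$ in the barrier height, and hence the much stronger restriction $\tau=o(\eps)$. The term of order $\tau$ cancels.

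Asymptotics that include the prefactor are known as Eyring-Kramers laws. The exponent alone is given by large deviation theory \cite{FJL,FW}. For reversible diffusions the prefactor was obtained in \cite{BEGK}. For the Allen-Cahn equation with space-time white noise it was obtained in \cite{Barret,BG} when $d=1$ and in \cite{BDW,TW} when $d=2$. These proofs rest on the explicit Gibbs measure. So do the finite dimensional nonreversible results of \cite{LMS,LPM}. With smooth noise, \eqref{sac} has no such measure. For this situation, formulas for the prefactor were derived by formal asymptotics in \cite{MS,BR,GSV}. To our knowledge, no Eyring-Kramers law has been proved for an SPDE whose invariant measure is not explicit. As a check, the excluded value $q_k=1$ gives $\rho_k=(\lambda_k-1)/(\lambda_k+2)$, which is the ratio of Hessian eigenvalues in \cite{BG}.

On the numerical side, \cite{KLL} was followed by strong rates \cite{KLL2,QW} and by long-time error estimates, see for example \cite{CHS,HOS}. Such estimates bound absolute errors and do not determine the relative size of an exponentially small transition probability. Large deviation principles for schemes \cite{CCHJ} concern the exponent only. We know of no earlier Eyring-Kramers law for a time discretization of an SPDE.

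The proof uses no invariant measure. We weight the occupation measure of the scheme by the exponential of a modified potential, prove that the weighted measures are tight, and determine the flux of their limits from a linear equation. Several ideas are borrowed. Modified potentials come from backward error analysis \cite{DF}, and barrier heights of scalar noisy maps were studied in the physics literature \cite{RT}. A Riccati equation for the fluctuations around a straight transition path appears in \cite{MS}. The cancellation in Proposition~\ref{prop:step} is the one behind Jarzynski's identity \cite{Jar}. The use of occupation measures follows \cite{Kurtz}. We do rely on the transition path being constant in space. The Dirichlet condition of \cite{KLL} and the case $\lambda_1\le1$ are not covered, and neither are steps $\tau\gg\sqrt\eps$.

Section~\ref{sec:pre} contains notation and two auxiliary results. In Section~\ref{sec:scalar} we construct the modified potential. Section~\ref{sec:apriori} gives exponential moment bounds up to the transition time, and Section~\ref{sec:conv} contains the main results.

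\section{Preliminaries}\label{sec:pre}

We write $\|\cdot\|$ for the norm of $H$ and $\|v\|_1^2=\|v\|^2+\|A^{\frac12}v\|^2$. Since $d\le3$, we have $H^1\subset L^6$. Throughout, $\eps$ is small, $0<\tau\le M\sqrt\eps$, and $\cT=\cT(\eps,\tau)$. The constants $c,C>0$ do not depend on $\eps$ or $\tau$, and $o(1)$ refers to $\eps\to0$, uniformly in $\tau$. A subscript indicates dependence on a test function.

Write $u=m+v$ with $m=\langle u,1\rangle$. Then $J(u)=F(m)+U(m,v)$, where
$$
U=\tfrac12\langle(A-1+3m^2)v,v\rangle+m\langle v^3,1\rangle+\tfrac14\langle v^4,1\rangle .
$$
Let $\gamma$ be the mean-zero part of $J'(u)=Au+f(u)$, which is the gradient of $U$ in $v$. Put
$$
g=-\partial_mU=-3m\|v\|^2-\langle v^3,1\rangle,\qquad s=U/\eps .
$$
Since $\lambda_1>1$ and $f'\ge-1$, the function $U(m,\cdot)$ is uniformly convex, with minimum $0$ at $v=0$. Also $\frac32m^2v^2+mv^3+\frac14v^4\ge c(m^2v^2+v^4)$. Hence
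\begin{equation}\label{coerc}
\|v\|_1^2+\|v\|_{L^4}^4+|g|\le CU,\qquad U\le\langle\gamma,v\rangle,\qquad U\le C\|\gamma\|^2 .
\end{equation}
A superscript $n$ means evaluation at $u^n$. Split $\sqrt{2\eps}\Delta W^n=\xi^n+w^n$ into its mean $\xi^n\sim N(0,2\eps\tau)$ and the independent remainder $w^n$. The scheme becomes
\begin{equation}\label{split}
m^n+\tau f(m^n)=m^{n-1}+\xi^n+\tau g^n,\qquad v^n+\tau\gamma^n=v^{n-1}+w^n .
\end{equation}

The first lemma explains the numbers $\rho_k$. Let $\mu_k(m)=\lambda_k-1+3m^2$.

\begin{lem}\label{lem:ric}
There are $\vartheta<1$ and functions $p_k,Y_k$ on $[-1,0]$, $k\ge1$, which are smooth in the interior and satisfy
\begin{equation}\label{ric}
\tfrac12fp_k'+q_kp_k^2-\mu_kp_k-3mf=0,\qquad fY_k'=2q_kp_kY_k .
\end{equation}
Moreover, $0\le p_k\le\vartheta\mu_k$ and $p_k\le C_kf$. The function $Y_k$ is Lipschitz and nondecreasing, with $Y_k(-1)=\rho_k$ and $Y_k(0)=1$. The product $\prod_k\rho_k$ is positive.
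\end{lem}

\begin{proof}
We drop the index $k$. The function $G(z)={}_2F_1(\beta-1,-\beta-1;\lambda;z)$ solves
$$
z(1-z)G''+(\lambda+z)G'+3qG=0 .
$$
Its derivative is $-(3q/\lambda)G_1$, where $G_1={}_2F_1(\beta,-\beta;\lambda+1;\cdot)$ is bounded on $[0,1]$. Gauss's formula gives $G(1)=\rho>0$. Put
$$
Y(m)=G(m^2),\qquad p(m)=-\frac{3mf(m)\,G_1(m^2)}{\lambda Y(m)} .
$$
Substitution gives \eqref{ric} as long as $Y>0$ (for $q=0$ by continuity in $q$).

For small $m<0$ we have $0<p<\vartheta\mu$. On $(-1,0)$, where $f>0$, \eqref{ric} gives $p'<0$ at any point where $p=0$. At any point where $p=\vartheta\mu$ it gives
$$
\tfrac12f\,(p-\vartheta\mu)'=\vartheta(1-q\vartheta)\mu^2-3(1-\vartheta)|m|f>0,
$$
provided that $\vartheta$ is close to $1$. One $\vartheta$ works for all $k$, since $\mu\ge\lambda_1-1$ and $\sup_{k\ge1}q_k<1$. Thus $p$ stays in $(0,\vartheta\mu)$ as $m$ decreases, and then $Y$ cannot vanish. This proves the assertions on $p$ and $Y$.

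Finally, $\log\rho$ vanishes at $\beta=1$, and its derivative in $\beta\in[1,2]$ is bounded uniformly in $\lambda\ge\lambda_1$. Hence $|\log\rho_k|\le Cq_k$, which is summable.
\end{proof}

Next we record a crude bound, which is needed only on an event of very small probability.

\begin{lem}\label{lem:crude}
There is $C_*$ such that $\E T_\tau\le e^{C_*/\eps}(1+\|u^0\|^2)$ for every initial value $u^0\in H$.
\end{lem}

\begin{proof}
Since $\langle f(u),u\rangle\ge\|u\|^2-1$, we have
$$
(1+2\tau)\,\E\big[\|u^n\|^2\,\big|\,\cF_{t_{n-1}}\big]\le\|u^{n-1}\|^2+3\tau .
$$
Hence the ball $\{\|u\|\le2\}$ is reached in mean time at most $\|u^0\|^2$, and second moments remain bounded from there on.

Start in this ball and take $t_j\in[1,2]$. By \eqref{coerc} and \eqref{split}, $\|v^n\|^2+c\tau|g^n|\le\|v^{n-1}+w^n\|^2$. So, conditionally on all the $\xi^n$, the mean of $\sum_{n\le j}\tau|g^n|$ is at most a constant $C'$. With probability at least $e^{-C/\eps}$ we therefore have both $\sum_{n\le j}\xi^n\ge5+2C'$ and $\sum_{n\le j}\tau|g^n|\le2C'$. As $f\le1$ on $(-\infty,1]$, \eqref{split} then forces $T_\tau\le t_j$. The claim follows by repeating such trials.
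\end{proof}

Fix $K=3C_*+3$. Call step $n$ \emph{regular} if $|\xi^n|+\|w^n\|_1\le\tau^{1/4}$. By Gaussian tail bounds, for every fixed $C'$,
\begin{equation}\label{irr}
\E\big[1+|\xi^n|^2+\|w^n\|^2;\ \text{step $n$ is irregular}\big]\le Ce^{-c/(\eps\sqrt\tau)}\le\tau e^{-C'/\eps}.
\end{equation}
Let $\zeta$ be the first $n$ for which step $n$ is irregular or $J(u^n)>K$. Put $N_*=\min(\zeta,T_\tau/\tau)$.

The iterate $u^n$ minimizes $J+\|\cdot-z\|^2/(2\tau)$, where $z=u^{n-1}+\xi^n+w^n$. So $J(u^n)\le J(z)\le K+1$ for a regular step $n\le N_*$. For such a step $U^n$ and $g^n$ are bounded, $|m^n-m^{n-1}|\le C\tau^{1/4}$, and $m^n$ lies in the interior of a fixed interval $[-b,(1+a)/2]$.

Until the proof of Theorem~\ref{thm:be}, we give every function of $u^n$ the value zero if step $n$ is irregular. For functions bounded by $e^{C/\eps}$, this changes a one-step expectation by $O(\tau e^{-1/\eps})$. Such terms are negligible in all that follows, and we do not display them.

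\section{The modified potential}\label{sec:scalar}

In scalar formulas we modify $f$ outside $[-b,(1+a)/2]$, so that it is smooth, negative outside $[-1,0]$, and constant near $\pm\infty$. This does not affect regular steps $n\le N_*$. Let
$$
R=(I+\tau f)^{-1},\qquad Ph(m)=\E h(R(m+\xi)),\qquad \xi\sim N(0,2\eps\tau).
$$
Thus $P$ is the transition operator of the first equation in \eqref{split} with $g=0$. Define
$$
\Phi(m)=\int_{-1}^m\Big(f+\frac\tau2ff'+\frac{\tau^2}{12}f^2f''\Big)\,\dd r .
$$
Then $\Phi'=f\,(1+O(\tau))$, and
\begin{equation}\label{barrier}
\Phi(0)=\frac14+\frac{\tau^2}2\int_{-1}^0r^3(1-r^2)^2\,\dd r=\frac14-\frac{\tau^2}{48}.
\end{equation}
The term of order $\tau$ is absent because $ff'$ integrates to zero between two zeros of $f$. Put
$$
\Theta(m,z)=\Phi(m)-\Phi(z)+\frac{(z+\tau f(z)-m)^2}{4\tau}.
$$

\begin{lem}\label{lem:theta}
On $\{|z-m|\le1\}$ the function $\Theta(m,\cdot)$ has a unique minimum point $z_*=m+\tau f(m)(1+O(\tau))$. Uniformly in $m\in\R$,
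$$
\Theta(m,z)=O(\tau^4)+(z-z_*)^2\Big(\frac1{4\tau}+O(\tau+|z-z_*|)\Big).
$$
\end{lem}

\begin{proof}
Differentiation gives $\partial_z^2\Theta=\frac1{2\tau}+O(\tau+|z-m|)$, and the equation $\partial_z\Theta=0$ gives the formula for $z_*$. It remains to show that the minimum is $O(\tau^4)$. Write $m=z-\tau(f+\tau r)$, with $f$ and its derivatives evaluated at $z$. For bounded $r$, Taylor's formula yields
\begin{align*}
\Theta&=\tau^2\Big(\frac{f^2f'}2-\frac{f^2f'}2\Big)+\tau^3\Big(\frac{r^2}4+\frac{rff'}2+\frac{f^2f'^2}4+\Big(\frac14-\frac16-\frac1{12}\Big)f^3f''\Big)+O(\tau^4)\\
&=\frac{\tau^3}4(r+ff')^2+O(\tau^4).
\end{align*}
The point $z_*$ corresponds to a bounded $r$, so the minimum is at least $-C\tau^4$. The equation $r=-ff'$ has a solution $z$, by contraction, so the minimum is at most $C\tau^4$.
\end{proof}

\begin{lem}\label{lem:lap}
Let $\varphi$ be smooth and bounded, with bounded derivatives. Uniformly in $m\in\R$,
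\begin{multline}\label{lap}
\E\big[(\varphi e^{\Phi/\eps})(R(m+\xi))\,R'(m+\xi)\big]\\
=e^{\Phi(m)/\eps}\Big(\varphi+\tau f\varphi'+O(\tau\sqrt\eps)|\varphi|+O_\varphi(\tau^2|f|+\tau\eps)\Big)(m),
\end{multline}
and
\begin{equation}\label{lap2}
P(\varphi e^{\Phi/\eps})=e^{\Phi/\eps}\big(\varphi+\tau(f\varphi)'+O_\varphi(\tau\sqrt\eps)\big).
\end{equation}
\end{lem}

\begin{proof}
The substitution $z=R(m+\xi)$ turns the left side of \eqref{lap} into
$$
e^{\Phi(m)/\eps}(4\pi\eps\tau)^{-\frac12}\int\varphi(z)e^{-\Theta(m,z)/\eps}\,\dd z .
$$
For $|z-m|>1$ we have $\Theta\ge c(z-m)^2/\tau$, and this part is negligible. On the rest, with $d=z-z_*$, Lemma~\ref{lem:theta} gives
$$
\big|e^{-\Theta/\eps}-e^{-d^2/(4\eps\tau)}\big|\le C\eps^{-1}(\tau^4+\tau d^2+|d|^3)\,e^{-d^2/(8\eps\tau)} .
$$
The normalized integral of the right side is $O(\tau^4/\eps+\tau^2+\tau\sqrt{\eps\tau})=O(\tau\sqrt\eps)$. Together with $|\varphi(z)-\varphi(m)|\le C_\varphi(\tau|f(m)|+|d|)$ and
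$$
\E\varphi(z_*+\xi)=\varphi+\tau f\varphi'+O_\varphi(\tau^2|f|+\tau\eps),
$$
this proves \eqref{lap}. To obtain \eqref{lap2}, apply \eqref{lap} to $(1+\tau f')\varphi$.
\end{proof}

We now introduce approximate scale functions. Write $x=(m+1)/\sqrt\eps$. Let $\chi_0$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Let $\chi_1$ be smooth and bounded, with bounded derivatives. Put
\begin{equation}\label{h}
\chi(m)=\chi_0(x)\chi_1(m),\qquad h(m)=\int_{-\infty}^m\chi e^{\Phi/\eps}\,\dd r .
\end{equation}
Let $I(m)=[-1,m]$ for $-1\le m\le0$ and $I(m)=[m,\infty)$ for $m>0$. By Laplace's method,
$$
\omega(m)=\eps^{-\frac12}\int_{I(m)}e^{(\Phi(r)-\Phi(m))/\eps}\,\dd r
$$
is bounded, and it tends to zero locally uniformly away from $\{-1,0\}$.

\begin{lem}\label{lem:h}
For $m\in[-b,a]$ we have $Ph-h=\tau(\eps\chi'e^{\Phi/\eps}+r)$, where
$$
|r|\le C_\chi\eps+\big(C|\chi_1|\omega+o_\chi(1)\big)\,\eps e^{\Phi/\eps}\,1_{\{m\ge-1\}}
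$$
and $C$ does not depend on $\chi_0,\chi_1$.
\end{lem}

\begin{proof}
Choose $x_0$ so that $\chi_0'$ is supported in $|x|\le x_0-1$. For $|x|\le x_0$, the function $h/\sqrt\eps$ has bounded derivatives in $x$. The first two moments of the increment of $x$ are $-\tau f/\sqrt\eps+O(\tau^2)$ and $2\tau+O(\tau^2)$, and the next two are $O(\tau^2)$. Hence
$$
Ph-h=\tau(\eps h''-fh')+O_\chi(\tau^2\sqrt\eps).
$$
Since $\eps h''-fh'=\eps\chi'e^{\Phi/\eps}+(\Phi'-f)h'$, this gives $r=O_\chi(\eps)$. For $x\le-x_0$ we have $h=0$ and $Ph=O_\chi(\sqrt\eps e^{-c/\tau})=O_\chi(\tau\eps)$.

For $x\ge x_0$ we differentiate. The derivative $(Ph)'$ is the left side of \eqref{lap} with $\varphi=\chi$. Replacing $\chi$ by $\chi_1$ there costs $O_\chi(e^{-c/\tau})e^{\Phi/\eps}=O_\chi(\tau\eps)e^{\Phi/\eps}$. Also $(\eps\chi_1'e^{\Phi/\eps})'=(f\chi_1'+O_\chi(\tau|f|+\eps))e^{\Phi/\eps}$. Therefore
$$
|r'|\le\big(C\sqrt\eps|\chi_1|+C_\chi(\tau|f|+\eps)\big)e^{\Phi/\eps}.
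$$
Integrate from $x=x_0$ if $m\le0$, and from $+\infty$, where $r$ vanishes, if $m>0$. The claim follows because $\int_{I(m)}|f|e^{\Phi/\eps}\le C\eps e^{\Phi(m)/\eps}$ and the weight $e^{\Phi/\eps}$ on $I(m)$ concentrates at $m$.
\end{proof}

To account for $g$, put $\hat m^n=R(m^{n-1}+\xi^n)$. For a regular step $n\le N_*$, \eqref{split} gives $m^n-\hat m^n=\tau g^n(1+O(\tau))$. So, for some $m'$ between these two points,
\begin{equation}\label{source}
\begin{gathered}
h(m^n)-h(\hat m^n)=\tau g^n\chi(m')e^{\Phi(m')/\eps}(1+O(\tau)),\\
|m'-m^n|+|\Phi(m')-\Phi(m^n)|\le C\tau\eps s^n .
\end{gathered}
\end{equation}

\section{A priori exponential bounds}\label{sec:apriori}

The natural Lyapunov function is $e^{(\Phi+U)/\eps}$. We adjust it slightly where $f<0$. Let $f^-=\max(-f,0)$ and, for $\eta\in(0,\frac14)$, $c_1>0$ and $\alpha>0$, put
\begin{gather*}
\Phi^\flat(m)=\int_{-1}^m(1-\eta1_{\{f<0\}})\Phi'\,\dd r,\\
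Z_0(m)=\eps e^{\Phi^\flat(m)/\eps-\alpha m},\qquad Z(u)=Z_0(m)e^{(1+c_1\tau)s}.
\end{gather*}
Thus $\Phi^\flat$ equals $(1-\eta)\Phi$ for $m<-1$, equals $\Phi$ on $[-1,0]$, and exceeds $\Phi$ for $m>0$.

\begin{prop}\label{prop:step}
There are $\eta,c_1,c,C_0$, independent of $\alpha$, such that for $\eps\le\eps_0(\alpha)$, on $\{n\le N_*\}$,
$$
\E[Z(u^n)\mid\cF_{t_{n-1}}]\le Z(u^{n-1})\exp\Big(\tau\Big(C_0-\frac c\eps\big(U^{n-1}+f^-(m^{n-1})^2\big)\Big)\Big).
$$
\end{prop}

\begin{proof}
Let $\Psi(m,v)=\Phi^\flat(m)-\eps\alpha m+U(m,v)$. We write $m,v,g,U$ for the values at time $n-1$, and $\xi,w$ for the noise in step $n$. We may assume that this step is regular.

\emph{The mean-zero part.} Let $\bar u$ be the result of the step with the same $\xi$ and with $w=0$, and let $\bar\gamma$ be its value of $\gamma$. Put $\delta=u^n-\bar u$ and $e=J'(u^n)-J'(\bar u)$. Then $\delta+\tau e=w$ and $\|\delta\|\le2\|w\|$. Moreover $\langle e,\cdot\rangle=B(\delta,\cdot)-\langle\delta,\cdot\rangle$ for the nonnegative form
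$$
B(\phi,\psi)=\langle A^{\frac12}\phi,A^{\frac12}\psi\rangle+\langle((u^n)^2+u^n\bar u+\bar u^2)\phi,\psi\rangle .
$$
The identity $\langle e,w\rangle=\langle e,\delta\rangle+\tau\|e\|^2$ gives $B(\delta,\delta)+\tau\|e\|^2\le B(\delta,w)+C\|w\|^2$. The energies are bounded, so $B(w,w)\le C\|w\|_1^2$. Hence
$$
|\langle\gamma^n-\bar\gamma,w\rangle|+\tau\|\gamma^n-\bar\gamma\|^2\le C\|w\|_1^2 .
$$
Choose $\sigma>0$ with $1-2\sigma>\sup_{k\ge1}q_k$. By convexity and \eqref{split},
\begin{equation}\label{vstep}
\begin{gathered}
U^n-U(m^n,v)\le\langle\gamma^n,w\rangle-\tau\|\gamma^n\|^2\le X-\sigma\tau\|\gamma^n\|^2,\\
X=\langle\bar\gamma,w\rangle-(1-2\sigma)\tau\|\bar\gamma\|^2+C\|w\|_1^2 .
\end{gathered}
\end{equation}
The coordinates of $w$ are independent $N(0,2\eps\tau q_k)$, they are independent of $\bar\gamma$, and $\sum_k(1+\lambda_k)q_k<\infty$. Integrating one coordinate at a time, we obtain, for any fixed value of the constant in $X$,
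\begin{equation}\label{X}
\E[e^{X/\eps}\mid\cF_{t_{n-1}},\xi]\le e^{C\tau}.
\end{equation}

\emph{Freezing $g$.} Let $z=R(m+\xi+\tau g)$. From the formula for $g$ and \eqref{coerc},
$$
|g^n-g|\le C|m^n-m|\,U+C\big(\sqrt U+\sqrt{U^n}\big)\big(\|w\|+\tau\|\gamma^n\|\big).
$$
Hence $|m^n-z|\le2\tau|g^n-g|\le C\tau^{1/4}(\tau U+\tau\|\gamma^n\|^2+\|w\|^2)$. The function $\Psi(\cdot,v)$ is Lipschitz on the relevant range. So \eqref{vstep} and $U^n\le C\|\gamma^n\|^2$ give, for some $c_1>0$ and with a larger constant in $X$,
\begin{equation}\label{frozen}
\Psi(m^n,v^n)+c_1\tau U^n\le\Psi(z,v)+C\tau^{5/4}U+X .
\end{equation}

\emph{The mean.} We have $\xi=r-\tau g$ with $r=z+\tau f(z)-m$. With $\Xi(m)=\Phi^\flat(m)-\Phi(m)-\eps\alpha m$, it follows that
$$
\Psi(z,v)-\frac{\xi^2}{4\tau}=\Phi(m)-\Theta(m,z)+\Xi(z)+U(z,v)+\frac{gr}2-\frac{\tau g^2}4 .
$$
Let $d=z-z_*$ and $f=f(m)$. Since $U$ is quadratic in its first argument and $r=2\tau f+d+O(\tau^2+\tau|d|)$,
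$$
U(z,v)+\frac{gr}2\le U-\frac{gd}2+C(\tau^2U+d^2).
$$
Between $m$ and $z_*$ the values of $f$ change only by a factor $1+O(\tau)$, and $\Xi'$ is Lipschitz. Hence
$$
\Xi(z)\le\Xi(m)-(1-C\tau)\eta\tau(f^-)^2+2\tau\eps\alpha f^-+\beta d+Cd^2,
$$
where $\beta=\Xi'(z_*)$ satisfies $|\beta|\le2\eta f^-+\eps\alpha$. Lemma~\ref{lem:theta} gives $\Theta\ge(1-C\tau)d^2/(4\tau)-C\tau^4$. We now integrate over $\xi$, using $d$ as the variable; the Jacobian is $1+O(\tau)$. The result is
$$
\E\big[e^{\Psi(z,v)/\eps};\,|\xi|\le\tau^{1/4}\big]\le\exp\big((\Psi(m,v)+\tau E)/\eps+C\tau\big),
$$
where
$$
E=-(1-C\tau)\eta(f^-)^2+2\eps\alpha f^-+(1+C\tau)\Big(\beta-\frac g2\Big)^2-\frac{g^2}4+C(\tau^3+\tau U).
$$
The leading terms in $g^2$ cancel. Since $g$ is bounded and $|g|\le CU$, we obtain, for small $\eta$ and then small $\eps$,
$$
E\le-\frac\eta4(f^-)^2+(C\eta+o(1))U+C\eps .
$$
Fix $\eta$ with $C\eta\le c_1/4$, and combine this with \eqref{X} and \eqref{frozen}.
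\end{proof}

The function $Z$ may still grow at the rate $C_0$. We compensate for this by adding a scale function.

\begin{prop}\label{prop:occ}
Let $N\le N_*$ be a bounded stopping time and $L=\cT+\E t_N$. Then
\begin{equation}\label{occ}
\E e^{\Phi^\flat(m^N)/\eps+s^N}+\E\sum_{n=0}^N\tau e^{\Phi^\flat(m^n)/\eps+s^n}\le\frac{CL}{\sqrt\eps},
\end{equation}
and $\Prob(N=\zeta)\le e^{-K/(3\eps)}L$.
\end{prop}

\begin{proof}
Take $h$ from \eqref{h}, with $\chi_0$ nondecreasing from $0$ at $x=0$ to $1$ at $x=1$. Let $\chi_1>0$ equal $e^{-\alpha m}$ on $[-b,1]$. By \eqref{source},
\begin{equation}\label{s2}
h(m^n)-h(\hat m^n)\le C\tau s^ne^{C\tau s^n}Z_0(m^n)\le\tau\big(\tfrac12Z+C_2Z_0\big)(u^n),
\end{equation}
with $C_2$ independent of $\alpha$.

For $\lambda\ge0$ we have $e^{\tau(C_0-\lambda)}-1\le\tau(2C_0-\frac12\min(\lambda,1/\tau))$. Hence Proposition~\ref{prop:step} provides $\varrho$ and $C_1$, independent of $\alpha$, such that the expected increment of $Z$ is at most
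$$
-\tau(C_2+1)Z\quad\text{if }f^->\varrho\sqrt\eps,\qquad\tau(C_1Z_0-Z)\quad\text{if }f^-\le\varrho\sqrt\eps .
$$
By Lemma~\ref{lem:h}, with $C$ independent of $\alpha$,
$$
Ph-h\le-\tau(\alpha-C)\,\eps e^{\Phi/\eps-\alpha m}1_{\{x\ge1\}}+C_\alpha\tau\sqrt\eps .
$$
Suppose that $f^-\le\varrho\sqrt\eps$ and $m<a$. If $x\ge1$, then $e^{\Phi^\flat/\eps}\le C_\varrho e^{\Phi/\eps}$. If $x<1$, then $Z_0\le C_{\varrho,\alpha}\eps$. We can therefore fix $\alpha$ so large that, at every state before $N_*$, the sum of the two increments above and of the right side of \eqref{s2} is at most $\tau(-\frac12Z+C\sqrt\eps)$. Summation gives
$$
(1-C\tau)\,\E Z(u^N)+\frac12\E\sum_{n<N}\tau Z(u^n)\le Z(u_0)+h(m^0)+C\sqrt\eps\,\E t_N .
$$
The initial terms are at most $e^{(J(u_0)+o(1))/\eps}=o(\sqrt\eps\,\cT)$. This proves \eqref{occ}.

If $J(u^N)>K$ after a regular step, then $\Phi^\flat(m^N)+U^N\ge K/2$. The bound on $\Prob(N=\zeta)$ now follows from \eqref{occ} and \eqref{irr}.
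\end{proof}

In particular, since $\Phi^\flat\ge0$ on the relevant range and $\Phi^\flat\ge c$ for $m\ge-\frac12$, \eqref{occ} and the Cauchy-Schwarz inequality give
\begin{equation}\label{cons}
\E\sum_{n\le N}\tau e^{s^n/2}\le C\eps^{-\frac14}L,\qquad\E\sum_{n\le N}\tau1_{\{m^n\ge-1/2\}}\le e^{-c/\eps}L .
\end{equation}

\section{The convergence results}\label{sec:conv}

Fix a sequence $\eps\to0$, with steps $\tau\le M\sqrt\eps$ and bounded stopping times $N\le N_*$. Let $L=\cT+\E t_N$ and $y=v/\sqrt\eps$. Define occupation measures by
\begin{align*}
\int\varphi\,\dd\nu_\eps&=\frac1L\,\E\sum_{n<N}\tau\varphi(x^n),\\
\int\varphi\,\dd\pi_\eps&=\frac{\sqrt\eps}L\,\E\sum_{n\le N}\tau1_{\{m^n\ge-1\}}e^{\Phi(m^n)/\eps}\varphi(m^n,y^n).
\end{align*}
The first describes the well. The second, a measure on $[-1,1]\times H$, describes the transition region. With $y_i=\langle y,e_i\rangle$, put
$$
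s_0=\frac12\sum_{i\ge1}\mu_i(m)y_i^2,\qquad g_0=-3m\|y\|^2 .
$$

\begin{lem}\label{lem:tight}
Along a subsequence, $\nu_\eps\to\nu$ and $\pi_\eps\to\pi$ weakly. The measure $\pi$ is carried by $[-1,0]\times H$, and $\int e^{s_0}\,\dd\pi<\infty$.
\end{lem}

\begin{proof}
By \eqref{occ}, $\int e^s\,\dd\pi_\eps\le C$, and the terms $n=0$ and $n=N$ contribute $o(1)$ to this integral. Since $s\ge c\|y\|_1^2$ and $H^1\subset H$ is compact, the measures $\pi_\eps$ are tight. On sets where $s$ is bounded, $s-s_0\to0$ and $g/\eps-g_0\to0$ uniformly. Lower semicontinuity gives the moment bound. The support property holds because $\Phi^\flat>\Phi$ for $m>0$.

For $\nu_\eps$, use the convex function $\psi(x)=\sqrt{1+x^2}$. By \eqref{split},
$$
\psi(x^n)+\tau\psi'(x^n)\frac{f(m^n)-g^n}{\sqrt\eps}\le\psi\Big(x^{n-1}+\frac{\xi^n}{\sqrt\eps}\Big).
$$
The conditional mean of the right side is at most $\psi(x^{n-1})+\tau$. For $m\le-\frac12$ we have $\psi'f/\sqrt\eps\ge c|x|-C$. Summing and using \eqref{cons}, we find $\E\sum_{n\le N}\tau|x^n|1_{\{m^n\le-1/2\}}\le CL$. With \eqref{cons}, this gives tightness.
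\end{proof}

Let $h_*$ be a function \eqref{h} with $\chi_1=1$ and $\chi_0$ nondecreasing. By Laplace's method,
\begin{equation}\label{hinf}
h_*(\infty)=(1+o(1))\sqrt{2\pi\eps}\,e^{\Phi(0)/\eps}.
\end{equation}
After passing to a further subsequence, the finite limits
$$
j=\lim\frac{\E h_*(m^N)}{\sqrt\eps L},\qquad\ell=\lim\frac{\E t_N}L=\nu(\R)
$$
exist. Our aim is to relate them.

\begin{lem}\label{lem:flux}
The $m$-marginal of $\pi$ has a continuous density on $[-1,0]$. Its value is $\ell/\sqrt\pi$ at $m=-1$ and $j$ at $m=0$.
\end{lem}

\begin{proof}
Let $h$ be any function \eqref{h}. Then $\sup|h-\chi_1(0)h_*|=o(\sqrt\eps\,\cT)$ and $h(m^0)=o(\sqrt\eps\,\cT)$. We sum the identity
$$
\E[h(m^n)-h(m^{n-1})\mid\cF_{t_{n-1}}]=(Ph-h)(m^{n-1})+\E[h(m^n)-h(\hat m^n)\mid\cF_{t_{n-1}}]
$$
up to $N$, divide by $\sqrt\eps L$, and apply Lemma~\ref{lem:h} and \eqref{source}.

The part of $\eps\chi'e^{\Phi/\eps}$ that contains $\chi_0'$ contributes $\chi_1(-1)\int\chi_0'e^{x^2}\,\dd\nu$ in the limit. The other terms in the region $x\le x_0+1$, with $x_0$ as in Lemma~\ref{lem:h}, are $O_\chi(\tau\eps e^{s/2})$ per step. They are negligible by \eqref{cons}. In the remaining region, \eqref{source} equals $\tau\eps e^{\Phi/\eps}(\chi_1g_0+o(1))$ for bounded $s$. It is always bounded by $C_\chi\tau\eps e^{\Phi/\eps}e^{s/2}$, which gives uniform integrability. We obtain
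\begin{equation}\label{flux}
\chi_1(0)j=\chi_1(-1)\int\chi_0'e^{x^2}\,\dd\nu+\int(\chi_1'+\chi_1g_0)\,\dd\pi+r_0,
\end{equation}
with $|r_0|\le C\limsup\int|\chi_1|\omega\,\dd\pi_\eps$.

First fix $\chi_0$ and let $0\le\chi_1\le1$. Then \eqref{flux} gives $\int\chi_1'\,\dd\pi\le C$, with $C$ independent of $\chi_1$. So the marginal of $\pi$ has a bounded density. In particular it has no atoms at $-1$ and $0$, and hence $r_0=0$.

Next take $\chi_1=1$. Then \eqref{flux} shows that $n_0=\int\chi_0'e^{x^2}\,\dd\nu$ is the same for all test functions $\chi_0'$ of integral one. Thus $\dd\nu=n_0e^{-x^2}\dd x$ and $\ell=\sqrt\pi\,n_0$.

Finally, for general $\chi_1$, \eqref{flux} says that the density at $m$ is $n_0+\int_{[-1,m]\times H}g_0\,\dd\pi$, and that this equals $j$ at $m=0$.
\end{proof}

\begin{lem}\label{lem:bulk}
Let $\varphi(m,y_1,\dots,y_k)$ be smooth, with compact support in $(-1,0)\times\R^k$. Then
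\begin{equation}\label{bulk}
\int\Big(\partial_m(f\varphi)+\sum_{i=1}^k\big(q_i\partial_i^2\varphi-\mu_iy_i\partial_i\varphi\big)+fg_0\varphi\Big)\,\dd\pi=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $G=e^{\Phi/\eps}\varphi$ and $\hat y^n=y^{n-1}+w^n/\sqrt\eps$. Averaging first over $w^n$ and then using \eqref{lap2}, we get
\begin{multline*}
\E[G(\hat m^n,\hat y^n)\mid\cF_{t_{n-1}}]-G(m^{n-1},y^{n-1})\\
=\tau e^{\Phi/\eps}\Big(\partial_m(f\varphi)+\sum_iq_i\partial_i^2\varphi+o(1)\Big)(m^{n-1},y^{n-1}).
\end{multline*}
If $m^{n-1}\notin[-1,0]$, the left side vanishes for regular steps.

Next, $m^n-\hat m^n=\tau g^n(1+O(\tau))$, and by \eqref{split} and \eqref{coerc},
$$
y_i^n-\hat y_i^n=-\tau\langle\gamma^n,e_i\rangle/\sqrt\eps=-\tau\big(\mu_i(m^n)y_i^n+O_i(\sqrt\eps s^n)\big).
$$
The mean value theorem, with the estimate in \eqref{source}, gives
$$
G(m^n,y^n)-G(\hat m^n,\hat y^n)=\tau e^{\Phi/\eps}\Big(fg_0\varphi-\sum_i\mu_iy_i\partial_i\varphi+o(1)e^{s/2}\Big)(m^n,y^n).
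$$
The left side vanishes if $m^n\notin[-1,0]$. Now sum up to $N$ and multiply by $\sqrt\eps/L$. The boundary terms tend to zero, since $|G|\le C\cT$. The bound $\int e^s\,\dd\pi_\eps\le C$ allows us to pass to the limit.
\end{proof}

\begin{prop}\label{prop:rate}
Uniformly in $0<\tau\le M\sqrt\eps$ and in bounded stopping times $N\le N_*$,
\begin{equation}\label{rate}
\frac{\E h_*(m^N)}{h_*(\infty)}=\frac{\E t_N}{\cT}+o(1)\Big(1+\frac{\E t_N}\cT\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda_k=\prod_{i\le k}\rho_i^{-1/2}$ and $\Lambda=\lim\Lambda_k$. By \eqref{cT}, \eqref{barrier} and \eqref{hinf}, it suffices to prove that $j=\Lambda\ell/\sqrt\pi$ for every sequence as above. Put
$$
\psi_k(m,y)=\prod_{i\le k}Y_i(m)^{-\frac12}\exp\big(\tfrac12p_i(m)y_i^2\big).
$$
By Lemma~\ref{lem:ric}, $\psi_k\le\Lambda e^{\vartheta s_0}$ and
$$
f\partial_m\psi_k+\sum_{i\le k}\big(q_i\partial_i^2-\mu_iy_i\partial_i-3mfy_i^2\big)\psi_k=0 .
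$$
For small $\delta$, let $\phi_\delta\in C_c^\infty(-1,0)$ equal $1$ on $[-1+\delta,-\delta]$. We take it monotone on each of the two remaining intervals, with $|\phi_\delta'|\le C/\delta$. We use \eqref{bulk} with $\varphi=\phi_\delta\psi_k/f$. This is justified by a cutoff in $y$ and dominated convergence, because $\vartheta<1$ and $e^{s_0}$ is integrable. The result is
\begin{equation}\label{last}
\int\phi_\delta'\psi_k\,\dd\pi=3\int\phi_\delta\,m\sum_{i>k}y_i^2\,\psi_k\,\dd\pi .
\end{equation}
Within distance $\delta$ of $m=-1$ we have $|\psi_k-\Lambda_k|\le C_k\delta e^{s_0}$. Within distance $\delta$ of $m=0$ we have $|\psi_k-1|\le C_k\delta e^{s_0}$. The integral of $e^{s_0}$ over these two strips tends to zero with $\delta$. By Lemma~\ref{lem:flux}, the left side of \eqref{last} therefore tends to $\Lambda_k\ell/\sqrt\pi-j$.

The right side is bounded in absolute value by $C(\lambda_{k+1}-1)^{-1}\int s_0e^{\vartheta s_0}\,\dd\pi$, uniformly in $\delta$. Letting $k\to\infty$ completes the proof.
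\end{proof}

We can now prove the Eyring-Kramers law for the scheme.

\begin{thm}\label{thm:be}
Assume \eqref{ass}. Let $u_0\in H^1(\cD)$ satisfy $J(u_0)<\frac14$ and $\langle u_0,1\rangle<0$, and let $a\in(0,1)$, $M>0$ and $r\ge0$. Then, as $\eps\to0$, uniformly in $0<\tau\le M\sqrt\eps$,
$$
\frac{\E T_\tau}{\cT(\eps,\tau)}\to1,\qquad\Prob\big(T_\tau>r\,\cT(\eps,\tau)\big)\to e^{-r}.
$$
\end{thm}

\begin{proof}
The left side of \eqref{rate} is at most $1$. Taking $N=\min(N_*,n)$ and letting $n\to\infty$, we see that $\E t_{N_*}\le2\cT$. We also see that \eqref{rate} and Proposition~\ref{prop:occ} hold for $N=N_*$. In particular,
$$
\Prob(N_*=\zeta)\le3e^{-K/(3\eps)}\cT\to0 .
$$
Off this event $m^{N_*}\ge a$, and $h_*(a)/h_*(\infty)\to1$. Hence \eqref{rate} gives $\E t_{N_*}/\cT\to1$.

To remove the stopping at $\zeta$, we use the Markov property and Lemma~\ref{lem:crude}, now for the true value of $u^\zeta$. We have $\|u^\zeta\|\le C(1+|\xi^\zeta|+\|w^\zeta\|)$. So \eqref{irr} and the choice of $K$ give
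$$
\E[T_\tau-t_{N_*}]\le e^{C_*/\eps}\,\E[1+\|u^\zeta\|^2;\,N_*=\zeta]\le Ce^{(C_*-K/3)/\eps}\,\cT=o(\cT).
$$
This proves the first assertion.

Let $G_\eps(r)=\Prob(T_\tau\le r\cT)$, and apply \eqref{rate} with $N=\min(N_*,\lfloor r\cT/\tau\rfloor)$. Since $h_*(-\frac12)/h_*(\infty)\to0$,
$$
\Big|G_\eps(r)-\int_0^r(1-G_\eps(r'))\,\dd r'\Big|\le o(1)+\Prob\big(N<N_*,\ m^N\ge-\tfrac12\big).
$$
By \eqref{cons}, the integral of the last term over $r>0$ tends to zero. So every limit $G$ of the monotone functions $G_\eps$ satisfies $G(r)=\int_0^r(1-G)$ for almost every $r$. Hence $G(r)=1-e^{-r}$.
\end{proof}

Because this result is uniform as $\tau\to0$, it carries over to the equation.

\begin{thm}\label{thm:sac}
Under the assumptions of Theorem~\ref{thm:be}, as $\eps\to0$,
$$
\frac{\E T}{\cT(\eps,0)}\to1,\qquad\Prob\big(T>r\,\cT(\eps,0)\big)\to e^{-r}.
$$
If $\tau/\sqrt\eps\to\theta\in[0,\infty)$, then $\E T_\tau/\E T\to e^{-\theta^2/48}$.
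\end{thm}

\begin{proof}
Fix $\eps$. It is standard that, under \eqref{ass}, the solution $u$ has continuous paths in $H^1$ and $J'(u)\in L^2_{\rm loc}([0,\infty);H)$ almost surely. Indeed, It\^o's formula for $J$ bounds $u$ in $H^1$, hence $f(u)$ in $H$, and maximal regularity for the linear equation gives the rest; see \cite{Gess} and \cite[Section 3]{KLL}.

We first check that the scheme converges pathwise, by the convexity argument of \cite{NSV}. The error $e^n=u^n-u(t_n)$ satisfies
$$
e^n-e^{n-1}=\int_{t_{n-1}}^{t_n}\big(J'(u(t))-J'(u^n)\big)\,\dd t .
$$
Take the inner product with $e^n$, and use the convexity of $J+\frac12\|\cdot\|^2$ at $u^n$ and at $u(t)$. The terms $J(u^n)$ cancel, and
\begin{multline*}
\|e^n\|^2-\|e^{n-1}\|^2\le3\tau\|e^n\|^2\\
+2\int_{t_{n-1}}^{t_n}\Big(J(u(t_n))-J(u(t))+\langle J'(u(t)),u(t)-u(t_n)\rangle+\|u(t)-u(t_n)\|^2\Big)\,\dd t .
\end{multline*}
On a bounded time interval, the sum of the absolute values of the integrals tends to zero almost surely as $\tau\to0$. By Gronwall's lemma, so does $\max_n\|e^n\|$.

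Indicating the level by a superscript, we conclude that almost surely
$$
\limsup_{\tau\to0}T_\tau^{a/2}\le T^a\le\liminf_{\tau\to0}T_\tau^{(1+a)/2}.
$$
Theorem~\ref{thm:be} applies to both outer levels, with the same $\cT$. This gives the limit law of $T/\cT(\eps,0)$, and by Fatou's lemma also $\limsup\E T/\cT(\eps,0)\le1$. The matching lower bound follows from the limit law. The last assertion follows from $\cT(\eps,\tau)/\cT(\eps,0)=e^{-\tau^2/(48\eps)}$.
\end{proof}

\end{document}
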